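# Near-optimal prediction among highly correlated predictors without exhaustive search: a subspace approach

Claude

*Autonomous unpublished manuscript*

## Abstract

Best subset selection predicts a $k$-sparse linear response with error of order $\sigma^2k\log p/n$, however strongly the $p$ features are correlated. To do so it examines all $\binom pk$ models. We show that almost the same accuracy is available at an arbitrarily small fraction of that cost in the exponent. For every $\varepsilon>0$, we give an estimator that runs in time $p^{\varepsilon k}(np)^{O(1)}$ and has prediction error $O(\sigma^2kp^\varepsilon/n)$. The guarantee covers every design, every support and every $k$, and it is an oracle inequality with leading constant one. The only restriction is that the signal and its coefficients are at most $\exp(p^\eta)$ times the noise level, for some $\eta=\eta(\varepsilon)>0$. This answers a question of Chandrasekaran, Meka and Stavropoulos, who asked whether $o(p)$ observations and time $p^{o(k)}$ can suffice together. The proof replaces features by low-dimensional subspaces that small groups of correlated features share. As a result, the unit vectors of all $k$-feature subspaces lie, up to a negligible term, in $p^\varepsilon$ times the symmetric convex hull of $p^{\varepsilon k+3}$ computable directions.

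## 1 Introduction

A sparse linear model can be estimated from few observations even when its features cannot be told apart. Best subset selection attains prediction error of order $\sigma^2k\log p/n$ on every design, and this rate is essentially minimax (Foster and George, 1994; Raskutti et al., 2011). Faster methods such as the Lasso match it under restricted eigenvalue conditions (Bickel et al., 2009). Those conditions fail when predictors are nearly linearly dependent.

Zhang, Bien and Taeb (2025) argue that, under such dependence, a model $S$ should be represented by its feature subspace $\mathrm{col}(X_S)$. Many different models then become nearly interchangeable. They analyze this phenomenon for clusters of features and for a parent–child block. Their viewpoint raises a general question: *for an arbitrary design, do the feature subspaces overlap enough to make a search over all of them unnecessary?*

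The first challenge is cancellation. A signal can be a small difference of large terms, and it can be almost orthogonal to every feature that generates it. Cancellations can occur at many scales and can involve all $k$ features.

The second challenge is the dependence on $k$. In the usual high-dimensional regime, $k$ grows as a power of $p$. An error bound that is a large polynomial in $k$ is then no better than ordinary least squares. A useful bound must be nearly linear in $k$.

### 1.1 Our Contributions

Our first contribution is geometric (Theorem 2). For every design we compute at most $p^{\varepsilon k+3}$ unit vectors in which every $k$-sparse signal has an expansion with little cancellation. The $\ell_1$ norm of the expansion is at most $p^\varepsilon$ times the length of the signal, plus a negligible term. This factor does not grow with $k$.

Our second contribution is an estimator, *shared subspace pursuit* (SSP), described in Section 3. It runs in time $p^{\varepsilon k}(np)^{O(1)}$. With probability $1-\alpha$, its estimate $\widehat\mu$ of the mean response $\mu$ satisfies
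$$
\frac1n\|\widehat\mu-\mu\|^2\le\min_\beta\frac1n\|X\beta-\mu\|^2+\frac{\sigma^2p^\varepsilon\,(k+\log(1/\alpha))}{n}.
$$
Here $\beta$ ranges over $k$-sparse vectors, and $\|\beta\|$ and $\|\mu\|$ are at most $\sigma\exp(p^\eta)$ (Theorem 3). Corollary 4 gives the corresponding out-of-sample guarantee for Gaussian predictors with an unknown, arbitrary covariance matrix.

As an illustration, take $k=p^c$ with $0<c<1$ and polynomially bounded coefficients, and let $\varepsilon\to0$ slowly. Then $k^{1+o(1)}$ observations and time $p^{o(k)}$ suffice on every design. Exhaustive search takes time $p^{(1-c+o(1))k}$.

### 1.2 Related Work

The closest work is that of Kelner et al. (2023). They propose adapting a dictionary to the covariance matrix, and they ask how large the dictionary must be in general. For constant $k$ they obtain size $O(p^{k-1/2})$, with correlation of order $1/(k^{3/2}\log p)$ between each sparse signal and some dictionary element. We follow their dictionary formulation and their use of boosting. Theorem 2 accepts correlation $p^{-\varepsilon}$ and lowers the exponent to $\varepsilon k+3$, for all $k$.

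Chandrasekaran et al. (2025) give a polynomial-time method for arbitrary designs when the support is uniformly random. For worst-case supports, they ask whether constant prediction error is possible with $o(p)$ observations in time $p^{o(k)}$. Theorem 3 answers yes, subject to the bound on the coefficients, and with a sample size close to the statistical limit.

Several hardness results concern estimators that must return a sparse model (Zhang et al., 2014; Foster et al., 2015; Lin et al., 2026). In particular, exhaustive search is conditionally optimal for sparse least squares (Gupte and Vaikuntanathan, 2021). SSP returns a linear predictor that need not be sparse, so these results do not apply to it. For unrestricted predictors, there is evidence that polynomial-time methods need about $k^2$ observations (Buhai et al., 2024; Kelner et al., 2024). A bound nearly linear in $k$ is therefore expected to require superpolynomial time.

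We use several established ideas. Averaged projection matrices summarize families of subspaces in Taeb et al. (2020) and Zhang, Bien and Taeb (2025). The random walk argument in Lemma 1 adapts that of Arora et al. (2015). Section 3.2 combines multiplicative weights with the fingerprint idea of the container method (Balogh et al., 2015; Saxton and Thomason, 2015). We also use Maurey's sampling argument (Pisier, 1981) and matching pursuit (Mallat and Zhang, 1993).

### 1.3 Notation

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The orthogonal projection onto a subspace $W$ is $\mathcal P_W$. The columns of $X\in\mathbb R^{n\times p}$ are scaled so that $\|X_j\|\le1$. For a finite set $\mathcal D$ of unit vectors, let
$$
\|v\|_{\mathcal D}=\inf\Big\{\sum_{u\in\mathcal D}|a_u|:\ v=\sum_{u\in\mathcal D}a_uu\Big\}.
$$
Running times count operations on real numbers, and a symmetric eigendecomposition is charged a polynomial cost. Exponents written $O(1)$ are absolute. Other implied constants may depend on $\varepsilon$, but not on $n,p,k$ or $X$. Throughout, $p$ exceeds a constant $p_0(\varepsilon)$.

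## 2 Why are shared subspaces useful?

### 2.1 Removing cancellation via subspaces

Suppose that each feature is a combination of three latent factors plus a small perturbation. A combination of $k$ features may cancel every factor, so that only the perturbations remain. This cancellation need not split into small independent pieces.

Each individual factor, however, may be shared by only two of the selected features. Those two features can transfer their components along the factor to a common subspace, where the components cancel. Specifying that subspace adds little to the description of either feature.

We apply this idea to an arbitrary design. The signal is written as a sum of pieces $\xi_I$, indexed by small groups $I$ of selected features. Components are repeatedly transferred to subspaces shared by larger groups, and finally to one global subspace. The aim is to make $\sum_I\|\xi_I\|^2$ comparable to the squared length of the signal.

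### 2.2 Covering correlated pairs via subspaces

An arbitrary design has no given latent factors. The following lemma replaces them. Any correlation between two subspaces is either explained by one common subspace or confined to a small *cell*.

**Lemma 1.** *Let $V_1,\dots,V_P\subseteq\mathbb R^n$ have dimension at most $r$, where $r\ge1$. Give them weights $m_i\ge0$ with sum at most one. Let $\Gamma\ge1$, $\theta\in(0,1)$ and $h\in\mathbb N$, and put $\Delta=P^{2/h}$ and $H=400\Delta\log(2P)$. In time polynomial in $n,P,h$, one can compute a subspace $E\subseteq\sum_iV_i$ and a family of cells $C\subseteq\{1,\dots,P\}$ such that:*

1. *each cell has weight at most $1/\Gamma$, and each index belongs to at most $H$ cells;*
2. $\dim E\le320H\Delta\Gamma r(2r/\theta^2)^{2h}$;
3. *if no cell contains both $i$ and $j$ (possibly $i=j$), then for all $\xi\in V_i$ and $\xi'\in V_j$,*
$$
|\langle\xi,\xi'\rangle|\le\|\mathcal P_E\xi\|\,\|\mathcal P_E\xi'\|+\theta\|\xi\|\,\|\xi'\|.
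$$

We prove Lemma 1 in Appendix A.1. Naming a cell multiplies the number of descriptions of a feature by at most $H$. It divides the weight of the possible partners by $\Gamma$, which we take much larger than $H$.

### 2.3 Controlling the dependence on the sparsity

Cells are affordable when each selected feature interacts with boundedly many others. There are two ways this can fail. One feature may interact strongly with many others, or many weak interactions may add up.

In either case, revealing a few selected features shows that many more lie in a small set. We can then increase the prior weight of that set and start again. A potential argument shows that only a small fraction of the $k$ features ever needs to be revealed. This is the source of the exponent $\varepsilon k$.

## 3 SSP: An algorithm for prediction on arbitrary designs

Fix $\varepsilon\in(0,1)$ and set
$$
\gamma=\frac\varepsilon5,\qquad b=\Big\lceil\frac{20}{\varepsilon\gamma}\Big\rceil,\qquad D=b^22^b,\qquad\theta=\frac1{40D},\qquad\tau=\frac{\gamma}{2^{b+1}}.
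$$
Starting from $\gamma_{b+1}=\gamma$, define for $s=b+1,\dots,2$
$$
h_s=\Big\lceil\frac8{\tau\gamma_s}\Big\rceil,\qquad\gamma_{s-1}=\frac{\gamma_s}{12h_s}.
$$
Let $\Gamma_s=p^{\gamma_s}$ for $2\le s\le b$, and let $\Gamma_{b+1}=kp^{3\gamma}$. Finally, put
$$
t^\star=\lceil p^{\gamma_1}\rceil,\qquad N=1+\frac{\gamma}{\tau\gamma_2},\qquad N_1=b2^{N(b+1)}.
$$

### 3.1 Constructing shared subspaces

The construction takes a probability vector $\pi$ on the features. It proceeds in rounds $t=0,\dots,t^\star$ and does not use the response.

**Records.** A record describes a feature together with the cells it has joined. Formally, it is a set $T$ consisting of one feature index $j$, its *owner*, and some *tokens*. Each token $z$ names a cell and has a weight $q(z)<1$, defined below. Set
$$
\omega(T)=\frac{\pi_j+1/p}{2}\prod_{\text{tokens }z\in T}q(z).
$$
The records at round $t$ form a family $\mathcal T_t$, with $\mathcal T_0=\{\{j\}:j\le p\}$. For any set $a$, let
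$$
\nu_t(a)=\sum_{T\in\mathcal T_t,\ T\supseteq a}\omega(T).
$$

**Labels.** A label describes what a group of features has in common. It is a triple $c=(a,s,\mathcal F)$ with *level* $s\in\{1,\dots,b\}$, where:

- if $s=1$, then $a$ is a record in $\mathcal T_t$;
- if $s\ge2$, then $a$ is a nonempty set of tokens contained in such a record;
- $\mathcal F$ is a multiset of at most $b-s$ nonempty sets of tokens, each contained in $a$.

In the analysis, $s$ is the size of the group, and $\mathcal F$ lists what it shares with outside features. We say that $T$ *contains* $c$ if $a\subseteq T$, and we write $\nu_t(c)=\nu_t(a)$. There is also a *root* $\ast$, with $a=\varnothing$ and level $b+1$. It is not counted as a label.

The *parents* of $c$ are the root and the labels
$$
\big(a',\ s+|\mathcal G|,\ \{a'\cap f:\ f\in\mathcal F\setminus\mathcal G,\ a'\cap f\ne\varnothing\}\big),\qquad a'=\bigcap_{f\in\mathcal G}f.
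$$
There is one for each nonempty selection $\mathcal G$ of entries of $\mathcal F$ with $a'\neq\varnothing$. Counted with multiplicity, there are at most $2^{b-1}$ parents.

For $t\ge1$, the *predecessor* $c^-$ is obtained by deleting the token created in round $t-1$, if there is one, and discarding empty entries of $\mathcal F$. It is undefined if $a$ becomes empty.

**Subspaces.** We attach a subspace $W_t(c)$ to each label and to the root. Write
$$
\mathcal P_t(c)=\mathcal P_{W_t(c)},\qquad Q_t=\mathrm{Id}-\mathcal P_t(\ast),\qquad R_t(c)=\mathrm{Id}-2^{-b}\sum_{c'\text{ parent of }c}\mathcal P_t(c').
$$
Round $t$ has four steps.

1. **Inherit.** At $t=0$, assign $\mathrm{col}(X_j)$ to $(\{j\},1,\varnothing)$ and $\{0\}$ to the root. At later rounds, initialize $W_t(\ast)=W_{t-1}(\ast)$ and $W_t(c)=R_{t-1}(c^-)W_{t-1}(c^-)$. Use $\{0\}$ if $c^-$ is undefined.

2. **Cover.** Process the levels $s=2,\dots,b+1$ in order. Let $c$ be a label or the root, with set $a$ and level $s$. Its *items* are the labels $c'=(a',s',\mathcal F')$ with $a'\supseteq a$ and $s'<s$. Apply Lemma 1 to their subspaces, with weights $\nu_t(c')/(N_1\nu_t(c))$, the constant $\theta$, and
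$$
\Gamma=N_1\Gamma_s,\qquad r=p^{2\gamma_{s-1}},\qquad h=h_s.
$$
Add the resulting $E$ to $W_t(c)$. For each cell $C$, create a token $z=(t,c,C)$ with $q(z)=p^{-\tau\gamma_s}$.

3. **Average.** Add to $W_t(\ast)$ all eigenvectors of $\overline{\mathcal P}_t=\sum_{\text{labels }c}\nu_t(c)\mathcal P_t(c)$ whose eigenvalues exceed $1/(kp^{6\gamma})$. Consequently,
$$
\|Q_t\overline{\mathcal P}_tQ_t\|\le\frac1{kp^{6\gamma}}.\tag{1}
$$

4. **Extend.** A token $(t,c,C)$ is *available* to $T$ if $T$ contains a label in $C$. If $t<t^\star$, let $\mathcal T_{t+1}$ consist of $\mathcal T_t$ and the sets $T\cup\{z\}$ with $z$ available to $T$. Keep only records whose token weights have product at least $p^{-\gamma}$.

The last rule ensures that a record has at most $N$ elements. Hence it contains at most $N_1$ labels, and the weights in step 2 sum to at most one. All the subspaces lie in $\mathrm{col}(X)$.

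Fix an orthonormal basis for each subspace. The *atoms* of round $t$ are $0$, the vectors $\pm e$ for basis vectors $e$ of $W_t(\ast)$, and the vectors $\pm Q_te$ for basis vectors $e$ of the other subspaces.

### 3.2 Reducing the search space

Two labels are *linked* at round $t$ if $\|\mathcal P_t(c)Q_t\mathcal P_t(c')\|\ge p^{-\gamma}$. Two records are *adjacent* if they share a token or contain linked labels. A *test* is a set $U$ of features together with an integer *size*. We use two kinds.

- **Neighbor tests** have size one. Given $t$ and $T\in\mathcal T_t$, the set $U$ consists of the owners of records adjacent to $T$.
- **Direction tests** have any size $M\ge1$. Given $t$, a sum $u$ of $M$ atoms and a threshold $\vartheta>0$, the set $U$ consists of the owners of records that contain a label $c$ with $\|\mathcal P_t(c)u\|\ge\vartheta$. As $\vartheta$ varies, at most $p$ nonempty sets arise.

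To *apply* a test, multiply $\pi_j$ by $p^\gamma$ for $j\in U$, renormalize, and repeat Section 3.1 with the new prior. Let $\Pi$ contain all priors reached from the uniform prior by a sequence of tests of total size at most $2k/(b\gamma)$.

The dictionary $\mathcal D_\varepsilon(X,k)$ is formed as follows. For each $\pi\in\Pi$ and each round $t$, take all nonzero sums of $\lceil\varepsilon k/4\rceil$ atoms, and normalize them to unit length.

### 3.3 Algorithm description

Given $\varepsilon$, a noise level $\sigma$ and a failure probability $\alpha$, put $\varepsilon'=\varepsilon/8$. Let $\eta=\min\{\varepsilon',\eta_0(\varepsilon')/2\}$, with $\eta_0$ as in Theorem 2 below. Set
$$
B=e^{p^\eta},\qquad L=(p+1)^{\varepsilon'},\qquad m=\lceil26L^2\log B\rceil,
$$
$$
\Xi=2(p+1)^{\varepsilon'(k+1)+3}\log_2(B+1),\qquad\lambda=\sigma\sqrt{2\log(2\Xi^{m+1}/\alpha)}.
$$

**Algorithm 1 (Shared subspace pursuit).** Start from $\widehat\mu=0$. Repeat the following at most $m$ times, and then return $\widehat\mu$.

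1. Append the column $\widehat\mu/\|\widehat\mu\|$ to $X$, using a zero column if $\widehat\mu=0$. Call the result $X'$ and compute $\mathcal D=\mathcal D_{\varepsilon'}(X',k+1)$.
2. Choose $u\in\pm\mathcal D$ to maximize $\widehat c=\langle u,y-\widehat\mu\rangle$. If $\widehat c\le4\lambda$, stop.
3. Replace $\widehat\mu$ by $\widehat\mu+2^i\lambda u$, where $i$ is the largest integer with $2^i\lambda\le\widehat c$.

## 4 Theoretical properties of SSP

### 4.1 Setup

The design $X$ is fixed and arbitrary, and $1\le k\le p$. We observe $y=\mu+\zeta$, where
$$
\mathbb P\big(|\langle u,\zeta\rangle|>x\big)\le2e^{-x^2/(2\sigma^2)}\qquad\text{for all unit vectors }u\text{ and all }x>0.\tag{2}
$$
The mean $\mu$ need not follow a linear model.

### 4.2 Short expansions and prediction error

**Theorem 2.** *Let $\varepsilon\in(0,1)$, $\eta_0(\varepsilon)=\gamma_1/2$ and $p\ge p_0(\varepsilon)$. The dictionary $\mathcal D=\mathcal D_\varepsilon(X,k)$ has at most $p^{\varepsilon k+3}$ elements, and it is computed in time $p^{\varepsilon k}(np)^{O(1)}$. Every $k$-sparse $\beta$ satisfies*
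$$
\|X\beta\|_{\mathcal D}\le p^\varepsilon\Big(\|X\beta\|+e^{-p^{\eta_0}}\|\beta\|\Big).
$$

We prove Theorem 2 in Appendix A.3. It converts sparsity into a convex constraint whose scale is the length of the signal. The size of the original coefficients matters only through an exponentially small term.

**Theorem 3.** *Let $\varepsilon,\alpha\in(0,1)$, $p\ge p_0(\varepsilon)$ and $B=\exp(p^\eta)$. Assume (2) and $\|\mu\|\le B\sigma$. SSP runs in time $p^{\varepsilon k}(np)^{O(1)}$ and returns $\widehat\mu\in\mathrm{col}(X)$. With probability at least $1-\alpha$,*
$$
\|\widehat\mu-\mu\|^2\le\min_{\|\beta\|_0\le k,\ \|\beta\|\le B\sigma}\|X\beta-\mu\|^2+\sigma^2p^\varepsilon\big(k+\log(1/\alpha)\big).
$$

We prove Theorem 3 in Appendix A.4. The remainder is within a factor $p^\varepsilon$ of the risk $\sigma^2k$ of least squares on a known set of $k$ linearly independent features.

### 4.3 Theoretical analysis beyond fixed designs

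**Corollary 4.** *Let $\varepsilon,\eta,p$ be as in Theorem 3, and let $n\le p$. Let $(x_i,y_i)$, $i\le2n$, be independent, with $x_i\sim\mathcal N(0,\Sigma)$ and $y_i$ equal to $x_i^\top\beta^\star$ plus independent $\mathcal N(0,\sigma^2)$ noise. Suppose that $\Sigma_{jj}\le1$, that $\mathrm{Var}(y_i)\le1$, and that $\beta^\star$ is $k$-sparse with $\|\beta^\star\|\le\exp(p^{\eta/2})$.*

*Without knowing $\Sigma$ or $y_{2n}$, one can compute in time $p^{\varepsilon k}(np)^{O(1)}$ a prediction $\widehat y$ such that, with probability at least $0.9$,*
$$
(\widehat y-x_{2n}^\top\beta^\star)^2=O(kp^\varepsilon/n).
$$

We prove Corollary 4 in Appendix A.5.

## 5 Discussion

Feature subspaces overlap enough, on every design, for near-minimax prediction at an arbitrarily small fraction of the exponent of exhaustive search. No clustering or other dependency structure has to be specified.

The result is asymptotic. Our $p_0(\varepsilon)$ is very large and our $\eta$ is very small, so SSP is not a practical procedure. Three questions remain open. Can the factor $p^\varepsilon$ be replaced by $C(\varepsilon)\log p$? Can the bound on the coefficients be removed while keeping the error linear in $k$? Can the running time be lowered to $2^{O(k)}(np)^{O(1)}$?

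## A Proofs

### A.1 Proof of Lemma 1

Maintain a symmetric set of unresolved ordered pairs, initially all $P^2$ pairs. We describe one pass, which resolves at least a fraction $1/(170\Delta)$ of them.

Let $\varrho$ be the uniform distribution on the unresolved pairs, and let $\mathrm{vol}$ be its marginal. Call $i$ *active* if $\mathrm{vol}(i)>0$ and $m_i\le10\,\mathrm{vol}(i)$. The other indices have total volume at most $1/10$. On the active indices, define
$$
(Af)(i)=\frac1{\mathrm{vol}(i)}\sum_{j\text{ active}}\varrho(i,j)f(j).
$$
This operator is self-adjoint on $L^2(\mathrm{vol})$, and it is a contraction on both $L^1(\mathrm{vol})$ and $L^2(\mathrm{vol})$. Norms of functions below are in $L^2(\mathrm{vol})$. Put $\delta_i=\mathbf 1_{\{i\}}/\mathrm{vol}(i)$ and $N_0=320\Delta\Gamma$.

**Step 1: extract a cell if $\|A^h\delta_i\|^2>N_0$ for some active $i$.** Since $\|\delta_i\|^2\le P^2$, there is an $s<h$ such that $f=A^s\delta_i$ and $g=Af$ satisfy $\|g\|^2\ge\|f\|^2/\Delta$. Also $\|g\|^2>N_0$.

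Let $C_0=\{f>20\Gamma\}\cup\{g>20\Gamma\}$. The functions $f$ and $g$ are nonnegative with integral at most one. Hence $\mathrm{vol}(C_0)\le1/(10\Gamma)$, so $C_0$ has weight at most $1/\Gamma$. Outside $C_0$, each function has squared norm at most $20\Gamma$. Therefore
$$
\langle A(f\mathbf 1_{C_0}),g\mathbf 1_{C_0}\rangle\ge\|g\|^2-2\sqrt{20\Gamma\Delta}\,\|g\|\ge\|g\|^2/2.
$$
Thus the restriction of $A$ to $C_0$ has norm at least $1/(2\sqrt\Delta)$.

Start from $C=C_0$, and repeatedly delete an index $j$ with $\varrho(\{j\}\times C)<\mathrm{vol}(j)/(17\Delta)$. Suppose that every index is deleted. Orient each pair away from the index deleted first. Cauchy–Schwarz then bounds the norm of the restriction by $2/\sqrt{17\Delta}<1/(2\sqrt\Delta)$, a contradiction.

So a nonempty $C$ remains, and $\varrho(C\times C)\ge\mathrm{vol}(C)/(17\Delta)$. Output $C$ as a cell and mark the pairs in $C\times C$ as resolved. Deactivate $C$ and repeat, keeping $\varrho$ and $\mathrm{vol}$ fixed. If the cells of this pass reach total volume $1/10$, the pass is complete.

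**Step 2: otherwise, extract a subspace.** Now the pairs of active indices have $\varrho$-mass at least $3/5$. The kernel of $A^{2h}$ satisfies $\langle A^h\delta_i,A^h\delta_j\rangle\le N_0$.

Put $d_0=(\theta^2/(2r))^{2h}/N_0$. Let $E'$ be spanned by the eigenvectors of $\sum_{i\text{ active}}\mathrm{vol}(i)\mathcal P_{V_i}$ with eigenvalues above $d_0$. Then $\dim E'\le r/d_0$.

Define the matrix-valued function $Z_i=\mathcal P_{E'^\perp}\mathcal P_{V_i}\mathcal P_{E'^\perp}$, and use the trace inner product. We have $\|Z\|^2\le r$ and $\mathrm{trace}(Z_iZ_j)\ge0$. Consequently,
$$
\langle Z,A^{2h}Z\rangle\le N_0\,\mathrm{trace}\Big[\Big(\sum_{i\text{ active}}\mathrm{vol}(i)Z_i\Big)^2\Big]\le N_0d_0r.
$$
Hölder's inequality for the spectral measure of $A$ gives
$$
\langle Z,AZ\rangle\le r(N_0d_0)^{1/(2h)}=\theta^2/2.
$$
By Markov's inequality, pairs of total mass at least $3/5-1/2$ satisfy $\mathrm{trace}(Z_iZ_j)\le\theta^2$. For these pairs, $\|\mathcal P_{V_i}\mathcal P_{E'^\perp}\mathcal P_{V_j}\|\le\theta$. Thus property 3 holds for them whenever $E\supseteq E'$. Add $E'$ to $E$ and mark these pairs as resolved.

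**Step 3: conclude.** At most $1+340\Delta\log P\le H$ passes are needed. The cells from one pass are disjoint, and each pass adds at most $r/d_0$ dimensions. This proves properties 1 and 2. ∎

### A.2 Preliminaries

From now on, put $r=p^{2\gamma_b}$, so that $r\le p^{\gamma/6}$.

**Lemma 5.** *For every prior $\pi$ and every round $t$, the following hold.*

1. *A label of level $s$ has $\dim W_t(c)\le p^{2\gamma_s}$, and $\dim W_t(\ast)\le kp^{7\gamma}$. There are $O(p^{1+\gamma})$ labels and at most $p^2$ atoms.*
2. *Let $t<t^\star$. If $a$ contains no token created in round $t$, then $\nu_{t+1}(a)\le(1+1/t^\star)\nu_t(a)$. If $z=(t,c,C)$ and $c$ has level $s$, then $\nu_{t+1}(\{z\})\le\nu_t(c)/\Gamma_s$.*
3. *Every neighbor test satisfies $kp^\gamma\pi(U)\le1$. Every direction test with $u=Q_tu$ satisfies $kp^\gamma\pi(U)\le2p^{-4\gamma}\|u\|^2/\vartheta^2$.*

*Proof.* We prove parts 1 and 2 together, by induction on $t$ and then on $s$. Part 2 at earlier rounds gives $\nu_t(\varnothing)\le e$. Each record has weight at least $p^{-1-\gamma}/2$, which bounds the numbers of records and labels.

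An application of Lemma 1 at level $s$ therefore has $P\le p^2$ and $\Delta\le p^{\tau\gamma_s/2}$. Since $2\gamma_{s-1}(2h_s+1)\le\gamma_s/2$, it adds
$$
O\big(\Gamma_s\,p^{\tau\gamma_s+\gamma_s/2}\log p\big)
$$
dimensions. Inheritance does not increase dimension. The total over all rounds is thus at most $\Gamma_sp^{\gamma_s}$. The averaging step adds $O(rkp^{6\gamma})$ dimensions to the root per round. This proves part 1.

At level $s$, at most $(N_1+1)N_1H$ tokens are available to a given record. The weights of all tokens available to it therefore sum to
$$
\sum_{s=2}^{b+1}O\big(p^{-\tau\gamma_s/2}\log p\big)\le1/t^\star.
$$
This gives the first claim of part 2. For the second,
$$
\nu_{t+1}(\{z\})\le\sum_{c'\in C}\nu_t(c')\le\nu_t(c)/\Gamma_s.
$$

For part 3, note that the owners of any family of records have $\pi$-mass at most $2p^\gamma$ times the family's $\omega$-mass.

A record that holds $(t',c,C)$ also holds every token in the set of $c$, and those tokens are older. By descent, two records that share a token also share a token created by the root. By part 2, the records holding any one root token have mass at most $e/(kp^{3\gamma})$.

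For a fixed label $c$, inequality (1) gives
$$
\sum_{c'}\nu_t(c')\,\|\mathcal P_t(c)Q_t\mathcal P_t(c')\|^2\le\frac r{kp^{6\gamma}}.
$$
So the records containing a label linked to $c$ have mass at most $r/(kp^{4\gamma})$. A record has boundedly many tokens and labels. Hence a neighbor test has $\pi(U)=O(p^{-2\gamma}/k)$.

Finally, if $u=Q_tu$, then (1) gives $\sum_c\nu_t(c)\|\mathcal P_t(c)u\|^2\le\|u\|^2/(kp^{6\gamma})$. Markov's inequality completes the proof. ∎

Fix a set $S$ of $k$ features. A test of size $M$ *succeeds* if
$$
|S\cap U|\ge\max\{bM,\ kp^\gamma\pi(U)\}.
$$
Call $\pi$ *regular* for $S$ if none of its tests succeeds.

**Lemma 6.** *We have $|\Pi|\le2p^{\varepsilon k/2}$, and every $S$ has a regular prior in $\Pi$.*

*Proof.* By Lemma 5, each prior has at most $p^{4M}$ tests of size $M$. Put $M^\star=2k/(b\gamma)$. The number of sequences of total size at most $M^\star$ is at most
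$$
\sum_{0\le i\le M^\star}(2p^4)^i\le2p^{5M^\star}\le2p^{\varepsilon k/2}.
$$

Start from the uniform prior and apply successful tests for as long as one exists. The potential $\sum_{j\in S}\log(1/\pi_j)$ is nonnegative and starts at $k\log p$. A successful test of size $M$ decreases it by at least
$$
|S\cap U|\,\gamma\log p-kp^\gamma\pi(U)\ge\tfrac12\,bM\gamma\log p.
$$
The process therefore ends, with total size at most $M^\star$. ∎

Now let $\pi$ be regular for $S$. Fix a round $t$, and choose for each $j\in S$ a record $T_j\in\mathcal T_t$ owned by $j$. By regularity and Lemma 5(3), each $T_j$ is adjacent to fewer than $b$ of the chosen records.

For nonempty $I\subseteq S$, put $T_I=\bigcap_{j\in I}T_j$. Call $I$ a *group* if $T_I\ne\varnothing$. Groups have at most $b$ members, and each feature belongs to at most $2^{b-1}$ groups. The *view* of a group $I$ is the label
$$
\big(T_I,\ |I|,\ \{T_I\cap T_l:\ l\in S\setminus I,\ T_I\cap T_l\ne\varnothing\}\big),
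$$
where the last entry is a multiset. Its parents are exactly the root and the views of the groups that strictly contain $I$. Write $W_I$ for the subspace of this view and $\mathcal P_I$ for the projection onto it.

Two groups are *close* if they intersect or have members with adjacent records. Otherwise they are *far*. Each group is close to at most $D$ groups, including itself. Far groups have views that are not linked.

**Lemma 7.** *For any vectors $\xi_I\in W_I$,*
$$
\Big|\sum_{I,J\text{ far}}\langle Q_t\xi_I,Q_t\xi_J\rangle\Big|\le\frac18\sum_I\|\xi_I\|^2.
$$

*Proof.* Discard the groups with $\xi_I=0$ and put $e_I=Q_t\xi_I/\|\xi_I\|$. Let $g(I,J)=\langle e_I,e_J\rangle$ for far pairs, and let $g(I,J)=0$ otherwise. Define
$$
\rho=\max_{\mathcal A,\mathcal B}\frac{\big|\sum_{I\in\mathcal A,J\in\mathcal B}g(I,J)\big|}{\sqrt{|\mathcal A||\mathcal B|}},
$$
where the maximum is over nonempty families of groups.

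Let $\chi_1\ge\chi_2\ge\cdots$ be the norms $\|\xi_I\|$ in decreasing order. Integrating over their level sets bounds the sum in the lemma by
$$
\rho\Big(\sum_i\chi_i\big(\sqrt i-\sqrt{i-1}\big)\Big)^2\le\rho\,\big(1+\log(k2^b)\big)\sum_i\chi_i^2.
$$
It suffices to show that $\rho\le p^{-\gamma/4}$. Suppose otherwise. We construct a successful direction test.

**Step 1: use maximality.** Take maximizers with $s=|\mathcal A|\ge s'=|\mathcal B|$. Comparing $\mathcal A$ with $\mathcal A\setminus\{I\}$ shows that every $I\in\mathcal A$ satisfies
$$
\Big|\sum_{J\in\mathcal B}g(I,J)\Big|\ge\frac\rho2\sqrt{s'/s}.
$$
Since $|g|\le p^{-\gamma}$, we also have $s\ge\rho p^\gamma\ge p^{3\gamma/4}$. Set $M=\lfloor s/(200D)\rfloor$, so that $M\ge s/(400D)$.

**Step 2: sample atoms.** A unit vector in $W_J$ has coordinates of $\ell_1$ norm at most $\sqrt r$ in the chosen basis. Hence there is a random atom with mean $e_J/\sqrt r$ that is either zero or of the form $\pm Q_te$ with $e\in W_J$.

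Independently for $i\le M$, choose $J_i$ uniformly from $\mathcal B$ and draw such an atom $u_i$. Put
$$
u=\sum_iu_i,\qquad Z_I=\sum_i\langle e_I,u_i\rangle\,\mathbf 1\{J_i\text{ is far from }I\},\qquad\vartheta=\frac{M\rho}{4\sqrt{rss'}}.
$$
For $I\in\mathcal A$, Step 1 gives
$$
|\mathbb EZ_I|\ge2\vartheta\ge\frac{\rho}{800D\sqrt r}\ge p^{-\gamma}.
$$
Every summand of $Z_I$ is at most $p^{-\gamma}$ in absolute value. Writing $z$ and $v$ for the mean and variance of $Z_I$, we obtain
$$
\mathbb EZ_I^4\le8\big(z^4+3v^2+4z^2v\big)\le24\,(\mathbb EZ_I^2)^2.
$$
The Paley–Zygmund inequality gives $\mathbb P(|Z_I|\ge\vartheta)\ge1/50$. So, with probability at least $1/100$, at least $s/100$ groups in $\mathcal A$ have $|Z_I|\ge\vartheta$.

The definition of $\rho$ gives $\|\sum_{J\in\mathcal B}e_J\|^2\le(D+\rho)s'$. By Markov's inequality, some outcome in the preceding event also satisfies
$$
\|u\|^2\le200\Big(M+\frac{M^2(D+\rho)}{rs'}\Big).
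$$
For this outcome, $\|u\|^2/\vartheta^2=O(rsp^{\gamma/2})$.

**Step 3: verify success.** At most $DM\le s/200$ groups are close to a sampled $J_i$. For every other group, $Z_I=\langle e_I,u\rangle$, and so $\|\mathcal P_Iu\|\ge|Z_I|$. Thus at least $s/200$ groups satisfy $\|\mathcal P_Iu\|\ge\vartheta$.

The direction test defined by $u$ and $\vartheta$ contains all members of these groups. Hence
$$
|S\cap U|\ge\frac{s}{200\cdot2^b}\ge bM.
$$
Lemma 5(3) gives $kp^\gamma\pi(U)=O(sp^{-3\gamma})\le|S\cap U|$. The test succeeds, which contradicts regularity. ∎

### A.3 Proof of Theorem 2

By Lemmas 5 and 6,
$$
|\mathcal D|\le2p^{\varepsilon k/2}\,(t^\star+1)\,p^{2\lceil\varepsilon k/4\rceil}\le p^{\varepsilon k+3}.
$$
Each listed prior and each sum of atoms takes polynomial time, which gives the running time.

Let $\beta$ be supported on a set $S$ of size $k$, and take a regular prior from Lemma 6. We choose records $T_j\in\mathcal T_t$ and pieces $\xi_I\in W_I$, round by round, so that
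$$
X\beta-\sum_{\text{groups }I}\xi_I\in W_t(\ast).\tag{3}
$$
These choices are used only in the analysis. Initially $T_j=\{j\}$ and $\xi_{\{j\}}=\beta_jX_j$.

Write $\mathcal E=\sum_I\|\xi_I\|^2$. Let $\ell_I$ be the largest norm of a projection of $\xi_I$ onto the subspace of one of its parents.

Suppose that $I$ and $J$ are close and neither contains the other. Their views are both items of the view of $I\cup J$ if that set is a group, and of the root otherwise. Call $I$ and $J$ *paired* if their views share a cell in the corresponding application of Lemma 1. Let $\mathcal M$ be the family of groups that are paired with some group. We stop as soon as
$$
\sum_I\ell_I^2\le\theta^2\mathcal E\qquad\text{and}\qquad\sum_{I\in\mathcal M}\|\xi_I\|^2\le\theta^2\mathcal E.\tag{4}
$$

**Step 1: show that (4) implies $\mathcal E\le2\|X\beta\|^2$.** Let $I\ne J$ be close and not paired. Then
$$
|\langle\xi_I,\xi_J\rangle|\le\ell_I\|\xi_J\|+\ell_J\|\xi_I\|+\theta\|\xi_I\|\|\xi_J\|.
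$$
For nested groups this follows from the definition of $\ell$. For the others it follows from Lemma 1(3), because $E$ lies in the subspace of a common parent.

For paired groups we use the bound $\|\xi_I\|\|\xi_J\|$. Applying $Q_t$ to both vectors changes their inner product by at most $\ell_I\ell_J$.

By (4) and Cauchy–Schwarz, distinct close pairs contribute at most $5D\theta\mathcal E=\mathcal E/8$ in absolute value to $\|Q_t\sum_I\xi_I\|^2$. Far pairs contribute at most $\mathcal E/8$, by Lemma 7. The diagonal contributes at least $(1-\theta^2)\mathcal E$. Together with (3), this gives
$$
\|X\beta\|^2\ge\|Q_tX\beta\|^2\ge\mathcal E/2.
$$

If (4) fails and $t<t^\star$, we move to the next round by Steps 2 and 3.

**Step 2: assign tokens.** For each $I\in\mathcal M$, fix a paired group $J(I)$. Go through $\mathcal M$ in decreasing order of $\|\xi_I\|$, and select $I$ if $I\cup J(I)$ is disjoint from all previously selected unions. Each selection accounts for at most $2D^2$ members of $\mathcal M$. Hence
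$$
\sum_{I\text{ selected}}\|\xi_I\|^2\ge\frac1{2D^2}\sum_{I\in\mathcal M}\|\xi_I\|^2.\tag{5}
$$
For each selected $I$, add the token of a shared cell to every $T_j$ with $j\in K=I\cup J(I)$. This token is available to all these records. Call the assignment an *event for $K$*. Each record receives at most one token in the round.

We must check that the new records survive the weight cutoff. Fix $j$ and a set $K\ni j$ that has had an event before round $t$. Then $K$ is a group at round $t$.

Follow the quantity $\nu(T_K)$ from round zero, when it equals one. By Lemma 5(2), an event for $K$ with a token of level $s$ divides it by at least $\Gamma_s$. Any other round multiplies it by at most $1+1/t^\star$. At round $t$ it is at least $\omega(T_j)\ge p^{-1-\gamma}/2$. So the product of the factors $\Gamma_s$ over the events for $K$ is at most $2ep^{1+\gamma}\le p^2$.

There are at most $2^{b-1}$ such sets $K$, and $1/q(z)\le\Gamma_s^\tau$ for a token of level $s$. Therefore
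$$
\prod_{z\in T_j}q(z)\ge p^{-\tau2^b}=p^{-\gamma/2}.
$$
One more token leaves this product above $p^{-\gamma}$. Thus the new records belong to $\mathcal T_{t+1}$.

**Step 3: transfer components to parents.** Use the groups and subspaces of round $t$. In increasing order of $|I|$, define
$$
g_I=2^{-b}\sum_{\varnothing\ne J\subsetneq I}\mathcal P_I\widetilde\xi_J,\qquad\widetilde\xi_I=\xi_I+g_I\in W_I.
$$
Set $\xi_I^{\rm new}=R_I\widetilde\xi_I$, where $R_I$ is $R_t$ evaluated at the view of $I$. Groups that first appear in round $t+1$ receive the piece zero.

The predecessor of the new view of $I$ is its old view. By inheritance, $\xi_I^{\rm new}$ lies in the new $W_I$. Every component removed from a piece is either added to a larger group or lies in $W_t(\ast)$. Hence (3) is preserved.

Let $L_I=\langle\widetilde\xi_I,(\mathrm{Id}-R_I)\widetilde\xi_I\rangle$, $L_s=\sum_{|I|=s}L_I$ and $L_{<s}=\sum_{s'<s}L_{s'}$. Since $0\preceq R_I\preceq\mathrm{Id}$, and by Cauchy–Schwarz,
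$$
\|\xi_I^{\rm new}\|^2\le\|\widetilde\xi_I\|^2-L_I,\qquad\sum_{|I|\le s}\|g_I\|^2\le L_{<s}.\tag{6}
$$
Also $\ell_I\le\sqrt{2^bL_I}+\|g_I\|$, so
$$
\sum_I\ell_I^2\le2^{b+2}\sum_sL_s.\tag{7}
$$

**Step 4: show that a potential decreases.** Let $w\ge8b$ be a constant chosen below. Put $w_s=w^{2^{b-s}}$, so that $w_{s-1}=w_s^2$. Define
$$
F=\sum_Iw_{|I|}\,\phi_I\,\|\xi_I\|^2,\qquad\phi_I=2-\frac1{bN}\sum_{j\in I}|T_j|\in[1,2].
$$
Then $\mathcal E\le F\le2w_1\mathcal E$.

By (5), assigning the tokens decreases $F$ by at least
$$
G=\frac{w}{2D^2bN}\sum_{I\in\mathcal M}\|\xi_I\|^2.
$$
By (6), the transfer then changes $F$ by at most
$$
\sum_sw_s\Big(4\sqrt{\mathcal EL_{<s}}+2L_{<s}-L_s\Big).
$$
Put $\Lambda=\sum_sw_sL_s$. Since $w_s^2L_{<s}\le\Lambda$, we have
$$
4w_s\sqrt{\mathcal EL_{<s}}\le\frac\Lambda{4b}+16b\,\mathcal E,\qquad2w_sL_{<s}\le\frac\Lambda{4b}.
$$
Consequently,
$$
F^{\rm new}\le F-G-\Lambda/2+16b^2\mathcal E.
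$$

If the first condition in (4) fails, then (7) gives $\Lambda\ge w2^{-b-2}\theta^2\mathcal E$. If the second fails, then $G\ge w\theta^2\mathcal E/(2D^2bN)$. Choose $w$, depending only on $\varepsilon$, so large that in both cases
$$
F^{\rm new}\le F-\mathcal E\le\Big(1-\frac1{2w_1}\Big)F.
$$

Initially $F\le2w_1\|\beta\|^2$, and $t^\star\ge p^{2\eta_0}$. If we reach round $t^\star$, then $\mathcal E\le e^{-2p^{\eta_0}}\|\beta\|^2$. Combining this with Step 1, some round $t$ has a decomposition (3) with
$$
\mathcal E\le2A^2,\qquad\text{where }A=\|X\beta\|+e^{-p^{\eta_0}}\|\beta\|.
$$

**Step 5: draw the conclusion.** At that round,
$$
X\beta=\mathcal P_t(\ast)X\beta+\sum_IQ_t\xi_I.
$$
Expanding in the chosen bases writes $X\beta$ as a nonnegative combination of atoms. Its total weight $a$ satisfies
$$
a\le\sqrt{kp^{7\gamma}}\,\|X\beta\|+\sqrt{rk2^b\mathcal E}\le\sqrt k\,p^{4\gamma}A.
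$$

We may assume $X\beta\ne0$. Draw $M=\lceil\varepsilon k/4\rceil$ atoms independently in proportion to their weights, and let $u$ be $a/M$ times their sum. Then $\mathbb Eu=X\beta$. Every nonzero outcome is a multiple of an element of $\mathcal D$, so $\|u\|_{\mathcal D}\le\|u\|$. By convexity,
$$
\|X\beta\|_{\mathcal D}\le\mathbb E\|u\|\le\Big(\|X\beta\|^2+\frac{a^2}M\Big)^{1/2}\le A\Big(1+\frac{4p^{8\gamma}}\varepsilon\Big)^{1/2}\le p^\varepsilon A.\qquad∎
$$

### A.4 Proof of Theorem 3

The running time follows from Theorem 2, because $m=O(p^{3\varepsilon'})$. Every update lies in $\mathrm{col}(X)$.

**Step 1: control the noise.** Consider all sequences of at most $m$ updates in which $u$ is any signed element of the current dictionary and $2\le i\le\log_2(B+1)$. These sequences form a tree that does not depend on $y$, with at most $\Xi$ children per node. The dictionaries used in this tree contain at most $\Xi^{m+1}$ vectors in total.

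By (2), with probability at least $1-\alpha$, all these vectors satisfy $|\langle u,\zeta\rangle|\le\lambda$. We work on this event.

Suppose the algorithm is at a node of the tree and does not stop. Its step length $x$ lies in $(\widehat c/2,\widehat c\,]$. The loss $\|\mu-\widehat\mu\|^2$ therefore falls by at least
$$
2x(\widehat c-\lambda)-x^2\ge\widehat c^{\,2}/4.\tag{8}
$$
By induction, $\|\mu-\widehat\mu\|\le B\sigma$ and $\widehat c\le(B+1)\lambda$. Thus the algorithm stays in the tree, and $\|\widehat\mu\|\le2B\sigma$.

**Step 2: bound the excess loss.** Fix a $k$-sparse $\beta$ with $\|\beta\|\le B\sigma$, and put $v=X\beta-\widehat\mu$. This vector has a $(k+1)$-sparse representation in $X'$ with coefficient norm at most $3B\sigma$. Theorem 2 and the choice of $\eta$ give
$$
\|v\|_{\mathcal D}\le L(\|v\|+\sigma).
$$
Let $c=\max_{u\in\mathcal D}|\langle u,\mu-\widehat\mu\rangle|$, so that $c\le\widehat c+\lambda$. The excess loss satisfies
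$$
\begin{aligned}
\mathcal R&:=\|\mu-\widehat\mu\|^2-\|\mu-X\beta\|^2=2\langle v,\mu-\widehat\mu\rangle-\|v\|^2\\
&\le2cL(\|v\|+\sigma)-\|v\|^2\le2c^2L^2+\sigma^2.
\end{aligned}
$$

**Step 3: draw the conclusion.** If the algorithm stops early, then $c\le5\lambda$, so $\mathcal R\le50L^2\lambda^2+\sigma^2$.

Otherwise $c\le5\widehat c/4$ at every step. By (8), each step reduces $\mathcal R$ by at least $(\mathcal R-\sigma^2)/(13L^2)$. Initially $\mathcal R\le B^2\sigma^2$, so after $m$ steps $\mathcal R\le2\sigma^2$.

Finally,
$$
L^2\lambda^2=O\Big(\sigma^2p^{5\varepsilon'}k\log p+\sigma^2p^{2\varepsilon'}\log(1/\alpha)\Big).
$$
Since $\varepsilon'=\varepsilon/8$, both cases give the stated bound for $p\ge p_0(\varepsilon)$. ∎

### A.5 Proof of Corollary 4

Let $X$ be the $2n\times p$ matrix with rows $x_i$. Draw an independent uniformly distributed orthogonal matrix $O$, and put $A=OX$. By rotational invariance, $A$ and $O$ are independent.

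Let $z=(2y_1,\dots,2y_n,0,\dots,0)^\top$ and $J=\mathrm{diag}(\mathrm{Id}_n,-\mathrm{Id}_n)$. Let $\zeta_0$ consist of the first $n$ noise terms followed by $n$ zeros. Then
$$
Oz=A\beta^\star+OJO^\top A\beta^\star+2O\zeta_0.
$$

For a unit vector $u$, the variable $u^\top OJO^\top u$ has the law of $2\,\mathrm{Beta}(n/2,n/2)-1$. This is the law of one coordinate of a uniform point on the unit sphere in $\mathbb R^{n+1}$. It is therefore sub-Gaussian with scale $O(n^{-1/2})$. By polarization, conditionally on $A$, the vector $Oz-A\beta^\star$ satisfies (2) with scale $O(1+\|A\beta^\star\|/\sqrt n)$.

By Markov's inequality, with probability at least $0.98$ we have $\|A\beta^\star\|^2\le200n$ and $\|A\|_F^2\le200np$. On this event the noise scale is at most an absolute constant. The columns of $A/(15p)$ have norm at most one, and $15p\beta^\star$ satisfies the coefficient bound of Theorem 3.

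Apply SSP to the design $A/(15p)$ and the response $Oz$, with that constant noise scale and $\alpha=0.01$. With probability at least $0.97$,
$$
\|O^\top\widehat\mu-X\beta^\star\|^2=O(kp^\varepsilon).\tag{9}
$$

Set $\widehat y=(O^\top\widehat\mu)_{2n}$. Permute the last $n$ rows of $X$ and the corresponding columns of $O$. This preserves the joint distribution and leaves $A$ and $Oz$ unchanged. Hence the last $n$ coordinates of the error vector in (9) are exchangeable.

When (9) holds, at most one percent of these coordinates have a square exceeding $100/n$ times its right-hand side. The claim follows, with probability at least $0.96$. ∎
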